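\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.15in]{geometry}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}

\newcommand{\F}{\mathbf{F}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\T}{\mathcal{T}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Rep}{Rep}

\begin{document}

\title{Transfer and the Morava $K$-theory of extraspecial groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Morava $K$-theory of every extraspecial $p$-group is concentrated in even degrees, at all primes and heights. If the order of the group is neither $p^3$ nor $32$, then at every height $n\geq 2$ this ring is not spanned by transferred Euler classes. This disproves the conjecture that even groups are good in the sense of Hopkins, Kuhn and Ravenel. We also prove a corrected statement: the Morava $E$-theory of any even group is recovered from its transferred Euler classes by saturation with respect to the ideal $(p,u_1)$. Applications to Brown--Peterson cohomology and Chow rings follow.
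\end{abstract}

\maketitle

\section{Introduction}

Most of what is known about the Morava $K$-theory ring of a finite group $G$ has been obtained from Chern classes and transfers. Following Hopkins, Kuhn and Ravenel \cite{HKR}, one calls $G$ \emph{good} at height $n$ if $K(n)^*(BG)$ is spanned by transfers of Euler classes of complex representations of subgroups. We call $G$ \emph{even} at height $n$ if $K(n)^*(BG)$ vanishes in odd degrees. Good groups are even. Kriz \cite{Kr} and Kriz--Lee \cite{KL} found groups which are not good by finding classes of odd degree. It has been conjectured that this is the only obstruction, so that a group which is even at all heights is good; see \cite[Section 3.4]{BS2}. Our aim is to decide how much of the ring is determined by transfers and Chern classes, the question underlying the calculations of Bakuradze and Priddy \cite{BP}.

The answer depends on a calculation of independent interest. Let $p$ be a prime and let $G$ be an extraspecial group of order $p^{1+2m}$. Evenness is known for order $p^3$ \cite{TY} and order $32$ \cite{SY2,Sch}. For odd $p$, Yagita \cite{Y} treated the group of order $p^5$ and exponent $p$, and proved that its Brown--Peterson cohomology is even. For general $m$ and odd $p$, Brunetti \cite{Br} computed the $K(n)$-Euler characteristic.

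Our main result, Theorem \ref{ThmEven}, is that \emph{every finite $p$-group with commutator subgroup of order $p$, and in particular every extraspecial $p$-group, is even at all heights}. The proof does not use the ordinary cohomology of these groups. We work in Morava $E$-theory and keep track of the action of the group scheme $Q=\Spec E^0(BZ)$, where $Z$ is the center. For the Heisenberg group $P_m$ of order $p^{1+2m}$ we obtain an isomorphism of $Q$-modules
$$
E^0(BP_m)\cong\bigoplus_U \Delta_{\dim U}.
$$
Here $U$ runs over the isotropic subspaces of the symplectic space $P_m/Z$, and $\Delta_r$ is the ring of functions on the quotient of $Q$ by a universal level structure of rank $r$. In Section 3 we show that sums of the $\Delta_r$ are rigid, by an argument modelled on the lifting of permutation modules from characteristic $p$. This supplies an induction hypothesis which survives a $p$-fold cyclic covering. The induction is carried out in Section 4, where we use Kriz's approach to such coverings through the cohomology of the deck group.

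In Section 5 we show that \emph{an extraspecial group of order other than $p^3$ and $32$ is not good at any height $n\geq2$}. Thus the conjecture fails at every prime, and for odd $p$ it fails already in order $p^5$. The missing classes are Gysin images from products of projective spaces. The closest earlier result is due to Schuster and Yagita \cite{SY1}, who found a class in the Brown--Peterson cohomology of an extraspecial group of order $2^7$ which is not a transfer of Chern classes. Our use of Segre varieties was suggested by Karpenko's work on decomposable algebras \cite{Ka}.

Section 6 gives the statement which should replace the conjecture. Let $\T(G)\subseteq E^0(BG)$ be the span of the transferred Euler classes. We prove that \emph{for every finite group, $E^0(BG)/\T(G)$ is annihilated by a power of the ideal $(p,u_1)$}. It follows that for an even group
$$
E^0(BG)=\T(G)[1/p]\cap\T(G)[1/u_1].
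$$
So transfers and Euler classes still determine the ring, although they need not span it.

Section 7 contains applications, among them groups of odd order whose Chow rings are not generated by transferred Chern classes.

Throughout, $p$ is an arbitrary prime and $n\geq1$ is the height. In Sections 5 and 6 we assume $n\geq2$.

\section{Preliminaries}

Let $E$ be the Morava $E$-theory of the Honda formal group over $k=\F_{p^n}$. Put
$$
R=E^0=W(k)[[u_1,\ldots,u_{n-1}]],
$$
with maximal ideal $\mathfrak m$. By periodicity we place Chern classes and Gysin images in degree zero. We use the $p$-typical formal group law $F$ with
$$
[p](y)=py+_Fu_1y^p+_F\cdots+_Fu_{n-1}y^{p^{n-1}}+_Fy^{p^n}.
$$
The following facts about a finite group $G$ will be used.

\smallskip
(i) $E^*(BG)$ is finitely generated over $E^*$. The group $G$ is even if and only if $E^1(BG)=0$ and $E^0(BG)$ is free. In that case $E^*(BG)/\mathfrak m$ is obtained from $K(n)^*(BG)$ by extension of scalars. See \cite[Sections 2 and 8]{HS} and \cite[Section 3]{St2}.

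(ii) Let $\T(G)$ be the $R$-span of the classes $\Tr_H^Ge(W)$, where $W$ is a complex representation of a subgroup $H$. It is a subring of $E^0(BG)$, and these subrings are preserved by transfers and by pullback along homomorphisms \cite[Section 7]{HKR}. If $G$ is good then $\T(G)=E^0(BG)$, by (i) and Nakayama's lemma.

(iii) Abelian groups are good, and goodness is preserved by products and by wreath products with $\Z/p$ \cite[Theorem E]{HKR}. A representation of a $p$-group $G$ is monomial, so it is pulled back from a product of iterated wreath products. Hence its Chern classes lie in $\T(G)$.

(iv) There is an algebraically closed field $L\supset R$ and a natural ring isomorphism
$$
E^0(BG)\otimes_RL\cong\Map\bigl(\Hom(\Z_p^n,G)/G,\,L\bigr).
$$
After inverting $p$, the module $E^0(BG)$ is spanned by transfers from abelian subgroups. Both statements follow from \cite[Theorems C and D]{HKR}.

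\smallskip
Let $Q$ be the kernel of $p$ on the formal group, so that
$$
\OO(Q)=E^0(B\Z/p)=R[[y]]/([p](y)).
$$
A \emph{$Q$-module} over an $R$-algebra $S$ is a comodule over $S\otimes_R\OO(Q)$. If $Z\cong\Z/p$ is central in $G$, the multiplication $G\times Z\to G$ makes $E^0(BG)$ a $Q$-module over $R$. By (iv) the group $Q(L)$ is identified with
$$
\Omega=\Hom(\Z_p^n,\Z/p)=\F_p^n,
$$
and a $Q$-module over $L$ is a representation of $\Omega$. We write $\mathbf e_1,\ldots,\mathbf e_n$ for the standard basis of $\Omega$, and $\F_p^r$ for the span of the first $r$ of these vectors.

Next we recall Drinfeld's level structures; see \cite[Propositions 4.3 and 4.4]{D} and their proofs, or \cite{St1}. There are complete regular local rings
$$
R=R_0\subset R_1\subset\cdots\subset R_n
$$
with residue field $k$, where $R_r$ carries the universal level structure $\F_p^r\to Q(R_r)$. Let $x(v)\in R_r$ be the coordinate of the image of $v$, and put $x_i=x(\mathbf e_i)$. The elements $x(v)$ with $v\ne0$ are nonzero. The series
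$$
y_r=\varphi_r(y)=\prod_{v\in\F_p^r}\bigl(y+_Fx(v)\bigr)
$$
is an isogeny from $F$ to a formal group law $F_r$ over $R_r$. Its kernel $H_r$ is a subgroup of $Q$ of order $p^r$. There is a power series $g_r$ over $R_r$ with
\begin{equation}\label{eq:level}
[p](y)=y_r\,g_r(y_r),\qquad R_{r+1}=R_r[[t]]/\bigl(g_r(\varphi_r(t))\bigr),\quad t=x_{r+1}.
\end{equation}
In particular $R_{r+1}$ is free of rank $p^n-p^r$ over $R_r$, and $R_1/x_1=R/p$. The series $g_n$ is a unit. Comparing linear terms in \eqref{eq:level} gives
\begin{equation}\label{eq:p}
p=\varepsilon_r\gamma_r,\qquad \varepsilon_r=\prod_{0\neq v\in\F_p^r}x(v),\qquad \gamma_r=g_r(0).
\end{equation}

For $0\leq r\leq n$ define the \emph{standard module}
$$
\Delta_r=\OO(Q/H_r)=R_r[[y_r]]/(y_rg_r(y_r))\subseteq R_r\otimes_R\OO(Q),
$$
and put $\Delta_r=0$ for $r>n$. It is a $Q$-module over $R_r$, free of rank $p^{n-r}$. We also regard it as a $Q$-module over $R_\ell$ for each $\ell\leq r$. The group $GL_r(\F_p)$ acts on the $R$-algebra $R_r$, fixing $\varphi_r$ and permuting the $x(v)$. Hence there are isomorphisms of $Q$-modules over $R$
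\begin{equation}\label{eq:sym}
\Delta_r/x(v)\cong\Delta_r/x_1\qquad(0\neq v\in\F_p^r).
\end{equation}
These modules are free over $R/p$.

Finally, the identification $\Omega=Q(L)$ gives an embedding $R_n\subset L$. A level structure over $L$ is an injective homomorphism to $\Omega$. Therefore
\begin{equation}\label{eq:gen}
\Delta_r\otimes_{R_\ell}L\cong\bigoplus_\iota\Map\bigl(\Omega/\iota(\F_p^r),L\bigr),
\end{equation}
where $\iota$ runs over the injections $\F_p^r\to\Omega$ which are the identity on $\F_p^\ell$.

\section{Rigidity of the standard modules}

In this section we show that a sum of standard modules can be recognized from its generic fibre and a filtration of its special fibre.

\begin{Thm}\label{ThmRigid}
Let $M$ be a $Q$-module over $R_\ell$ which is free of finite rank over $R_\ell$. Let $D=\Delta_{j_1}\oplus\cdots\oplus\Delta_{j_c}$, where $\ell\leq j_a\leq n$. Suppose that

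{\rm(a)} $M\otimes_{R_\ell}k$ has a filtration by $Q$-submodules whose successive quotients are the modules $\Delta_{j_a}\otimes_{R_\ell}k$, $1\leq a\leq c$;

{\rm(b)} $M\otimes_{R_\ell}L\cong D\otimes_{R_\ell}L$ as representations of $\Omega$.

\noindent Then $M\cong D$ as $Q$-modules over $R_\ell$.
\end{Thm}

We need two lemmas. For $0\leq i\leq n$ let $Q_i=\Spec k[y]/(y^{p^i})$. This subgroup of $Q\otimes k$ is the special fibre of $H_i$. For a $Q$-module $V$ over $k$ put
$$
h_i(V)=\dim_kV^{Q_i}.
$$
Since taking invariants is left exact, $h_i$ is subadditive on filtrations.

\begin{Lem}\label{LemIneq}
Let $\ell<j\leq n$ and $\ell\leq i\leq n$. Put $V=\Delta_j\otimes_{R_\ell}k$ and $V'=\Delta_j\otimes_{R_{\ell+1}}k$. Then
$$
h_i(V)\leq(p^i-p^\ell)\,h_i(V')+(p^n-p^i)\,h_{i+1}(V'),
$$
where the last term is omitted if $i=n$.
\end{Lem}

\begin{proof}
For $\ell\leq b<n$ let $S_b=k[t]/(t^{p^n-p^b})$. By \eqref{eq:level} we have $R_{\ell+1}\otimes_{R_\ell}k=S_\ell$. Thus $V$ is free over $S_\ell$ and $V/tV=V'$. For $i=n$ the assertion follows from the $t$-adic filtration, so assume $i<n$. Put $V_b=V\otimes_{S_\ell}S_b$.

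Over $S_\ell$ we have $[p](t)=0$. As $F$ is $p$-typical, it follows that $[a](t)=at$ for $a\in\F_p$. So the image $\eta$ of $y_{\ell+1}$ in $S_\ell[[y]]$ is a unit multiple of $(y^p-t^{p-1}y)^{p^\ell}$, and
\begin{equation}\label{eq:eta}
\eta^{p^{b-\ell}}=\text{unit}\cdot\bigl(y^{p^{b+1}}-t^{(p-1)p^b}y^{p^b}\bigr).
\end{equation}
This series is an isogeny, namely $\varphi_{\ell+1}$ followed by a power of Frobenius. Let $J_b$ be its kernel over $S_b$. Modulo \eqref{eq:eta} one has $y^{p^n}\equiv t^{p^n-p^b}y^{p^b}$, which is zero over $S_b$. Hence $J_b$ is a finite flat subgroup of $Q\otimes S_b$. Its special fibre is $Q_{b+1}$.

Let $f\in V^{Q_i}$. We claim that for $\ell\leq b\leq i$ the image of $f$ in $V_b$ is $J_b$-invariant. Since $y_j$ is a power series in $y_{\ell+1}$, the coaction on $V$ factors through $Q/H_{\ell+1}$. In particular it sends $f$ to a finite sum
$$
\rho(f)=f+\sum_{a\geq1}f_a\eta^a,\qquad f_a\in V.
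$$
The powers $\eta^a$ with $a<p^{b-\ell}$ are part of a basis of $\OO(J_b)$. So the claim says that $f_a=0$ in $V_b$ for $0<a<p^{b-\ell}$. For $b=\ell$ there is nothing to prove.

Assume the claim for some $b<i$, and put $q=p^{b-\ell}$. We have $\rho(f)\equiv f$ modulo $y^{p^i}$. Take the coefficient of $y^{p^b}$ in this congruence, working in $V_b$. For $a>q$ the series $\eta^a$ is divisible by $y^{p^b+1}$, so \eqref{eq:eta} gives $t^{(p-1)p^b}f_q=0$ in $V_b$. As $V_b$ is free over $S_b$, we get $f_q=0$ in $V_{b+1}$.

Now $V_{b+1}$ is a comodule over $\OO(J_{b+1}/H_{\ell+1})=S_{b+1}[\eta]/(\eta^{pq})$. The coproduct of $\eta$ is $\eta\otimes1+1\otimes\eta$ plus terms of higher degree. Suppose that $f_a\neq0$ in $V_{b+1}$ for some $0<a<pq$, and take the least such $a$. Then $a>q$. For $0<c<a$, the coefficient of $\eta^{a-c}\otimes\eta^c$ in the coassociativity identity for $f$ gives $\binom acf_a=0$. This forces $a$ to be a power of $p$, contrary to $q<a<pq$. The claim follows.

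We therefore have an exact sequence
$$
0\to\bigl(t^{p^n-p^i}V\bigr)^{Q_i}\to V^{Q_i}\to (V_i)^{J_i}.
$$
The $t$-adic filtration of $t^{p^n-p^i}V$ has $p^i-p^\ell$ quotients, each isomorphic to $V'$. That of $V_i$ has $p^n-p^i$ quotients $V'$, on which $J_i$ acts through its special fibre $Q_{i+1}$. This proves the inequality.
\end{proof}

\begin{Lem}\label{LemHom}
For $\ell\leq i,j\leq n$, with tensor products taken over $R_\ell$,
$$
\dim_k\Hom_Q(\Delta_i\otimes k,\Delta_j\otimes k)\leq\dim_L\Hom_\Omega(\Delta_i\otimes L,\Delta_j\otimes L).
$$
\end{Lem}

\begin{proof}
Put
$$
d(\ell,i,j)=\sum_\iota\bigl|\Omega/(\F_p^i+\iota(\F_p^j))\bigr|,
$$
where $\iota$ runs over the injections $\F_p^j\to\Omega$ which are the identity on $\F_p^\ell$. By \eqref{eq:gen} this is the dimension of the invariants of $\F_p^i$ in $\Delta_j\otimes L$. By symmetry it is unchanged if $\F_p^i$ is replaced by another $i$-dimensional subspace containing $\F_p^\ell$. Applying \eqref{eq:gen} to $\Delta_i$, we see that the right side of the asserted inequality is $w\cdot d(\ell,i,j)$, where $w$ is the rank of $R_i$ over $R_\ell$.

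A composition series of the local ring $R_i\otimes k$ induces a filtration of $\Delta_i\otimes k$ with $w$ quotients, each equal to $\OO(Q_n/Q_i)$. A finite-dimensional Hopf algebra is free of rank one over its dual, so $\Hom_Q(\OO(Q_n/Q_i),V)\cong V^{Q_i}$. Hence the left side is at most $w\cdot h_i(\Delta_j\otimes k)$. It remains to show that
$$
h_i(\Delta_j\otimes_{R_\ell}k)\leq d(\ell,i,j).
$$

Fix $j$ and use descending induction on $\ell$, for all $i\geq\ell$ at once. If $\ell=j$, both sides are $p^{n-i}$. If $\ell<j$, sort the injections according to whether $\iota(\mathbf e_{\ell+1})$ lies in $\F_p^i$. This gives
$$
d(\ell,i,j)=(p^i-p^\ell)\,d(\ell+1,i,j)+(p^n-p^i)\,d(\ell+1,i+1,j),
$$
where terms with coefficient zero are omitted. Lemma \ref{LemIneq} completes the induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmRigid}]
Let $\ell\leq i\leq n$. There is a matrix over $R_\ell$ whose kernel over any $R_\ell$-algebra $S$ is $\Hom_Q(\Delta_i\otimes S,M\otimes S)$. Its rank over $k$ is at most its rank over $L$. Using in turn (a), Lemma \ref{LemHom}, (b) and this remark, we obtain
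\begin{align*}
\dim\Hom_Q(\Delta_i\otimes k,M\otimes k)&\leq\dim\Hom_Q(\Delta_i\otimes k,D\otimes k)\\
&\leq\dim\Hom_\Omega(\Delta_i\otimes L,D\otimes L)\\
&=\dim\Hom_\Omega(\Delta_i\otimes L,M\otimes L)\\
&\leq\dim\Hom_Q(\Delta_i\otimes k,M\otimes k).
\end{align*}
So all these numbers are equal.

Equality in the first line means that $\Hom_Q(\Delta_i\otimes k,-)$ is exact on each step of the filtration in (a). Taking $i=j_a$ and lifting the identity of the $a$-th quotient, we see that each step splits. Thus there is an isomorphism $D\otimes k\to M\otimes k$.

Equality in the last line means that the matrix has the same rank over $k$ and over $L$. Since $R_\ell$ is a local domain, the matrix is equivalent to a diagonal matrix with entries $0$ and $1$. Hence every map $\Delta_i\otimes k\to M\otimes k$ lifts to a map of $Q$-modules $\Delta_i\to M$. Our isomorphism therefore lifts to a map $D\to M$, which is an isomorphism by Nakayama's lemma.
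\end{proof}

\section{Morava $E$-theory of extraspecial groups}

Let $P_m$ be the set $\F_p^m\times\F_p^m\times\F_p$ with multiplication
$$
(a,b,c)(a',b',c')=(a+a',\,b+b',\,c+c'+a\cdot b').
$$
Its center $Z$ is the last factor, and the commutator is a symplectic form $\omega$ on $P_m/Z=\F_p^{2m}$. The number of isotropic subspaces of dimension $r$ is
$$
I_m(r)=\prod_{i=0}^{r-1}\frac{p^{2m-2i}-1}{p^{i+1}-1}.
$$
We put $I_m(-1)=0$. In this section we prove our main result.

\begin{Thm}\label{ThmEven}
{\rm(a)} $E^1(BP_m)=0$, and as a $Q$-module over $R$
$$
E^0(BP_m)\cong\bigoplus_{r\geq0}\Delta_r^{\oplus I_m(r)}.
$$

{\rm(b)} Every finite $p$-group whose commutator subgroup has order $p$ is even at every height.
\end{Thm}

\subsection{Cyclic coverings}

For an operator $\sigma$ with $\sigma^p=1$ write $N=1+\sigma+\cdots+\sigma^{p-1}$. The Tate cohomology groups are $\hat H^0=\ker(\sigma-1)/\operatorname{im}N$ and $\hat H^1=\hat H^{-1}=\ker N/\operatorname{im}(\sigma-1)$. The next lemma is a form of Kriz's criterion \cite{Kr}.

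\begin{Lem}\label{LemGysin}
Let $\lambda\colon G\to\Z/p$ be a surjection with kernel $H$, and let $z=\lambda^*(y)$. Let $\sigma$ be a generator of $G/H$, acting on $X=E^0(BH)$. Suppose that $E^1(BH)=0$ and $\hat H^1(X)=0$. Then $E^1(BG)=0$, and $M=E^0(BG)$ has the following properties.

{\rm(a)} Restriction induces an isomorphism $M/zM\cong X^\sigma$.

{\rm(b)} Multiplication by $z$ is injective on $zM$.

{\rm(c)} The rule $zf\mapsto\Res f$ induces an isomorphism $zM/z^2M\cong\hat H^0(X)$.
\end{Lem}

\begin{proof}
Let $S\to BG$ be the circle bundle defined by $\lambda$. Its total space is the mapping torus of a generating deck transformation of $BH$. The Wang sequence gives $E^0(S)=X^\sigma$ and $E^1(S)=X/(\sigma-1)X$. So the Gysin sequence reads
$$
E^1(BG)\xrightarrow{z}E^1(BG)\to X/(\sigma-1)X\xrightarrow{\partial}M\xrightarrow{z}M\xrightarrow{\Res}X^\sigma\to E^1(BG).
$$
The pullback of $S$ to $BH$ is $BH\times S^1$, which is the $p$-fold cover unwinding the mapping torus. By naturality $\Res\circ\partial=\pm N$. This map is injective on $X/(\sigma-1)X$, since $\hat H^1(X)=0$.

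It follows that $\partial$ is injective, and so $z$ is surjective on $E^1(BG)$. Since $z^{p^n}\in\mathfrak mM$, Nakayama's lemma gives $E^1(BG)=0$, and (a) follows. If $z^2f=0$, then $zf=\partial\xi$ for some $\xi$. Restricting to $H$ gives $N\xi=0$, whence $\xi=0$. This proves (b). Finally $zM\cong M/\operatorname{im}\partial$, and (c) follows from (a).
\end{proof}

\subsection{Tate cohomology of the standard modules}

For a $Q$-module $M$ over $R$ put
$$
X(M)=M\otimes_RR[[t]]/([p](t)).
$$
Let $\sigma$ be the action on $X(M)$ of the tautological point $t$ of $Q$. Then $\sigma^p=1$, and $\sigma$ commutes with the action of $Q$ on the first factor.

\begin{Prop}\label{PropTate}
Let $0\leq r\leq n$ and $X=X(\Delta_r)$. The following hold in the category of $Q$-modules over $R$.

{\rm(a)} $\hat H^1(X)=0$.

{\rm(b)} $X^\sigma$ has a filtration whose quotients are $p^r$ copies of $\Delta_r$ and one copy of $\Delta_{r+1}$.

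{\rm(c)} $\hat H^0(X)$ has a filtration whose quotients are $p^r(p^r-1)$ copies of $\Delta_r/x_1$ and $p^{r+1}$ copies of $\Delta_{r+1}/x_1$.
\end{Prop}

\begin{proof}
Put $s=\varphi_r(t)$ and $g=g_r(s)$. By \eqref{eq:level},
$$
X=\Delta_r\otimes_{R_r}R_r[[t]]/(sg),\qquad \sigma(y_r)=y_r+_{F_r}s.
$$
Let $Y=X/gX$ and $W=X/sX$. There are exact sequences
\begin{equation}\label{eq:two}
0\to W\xrightarrow{g}X\to Y\to0,\qquad 0\to Y\xrightarrow{s}X\to W\to0.
\end{equation}
The module $W$ is a sum of $p^r$ copies of $\Delta_r$, and $\sigma$ acts trivially on it. So $\hat H^1(W)=0$ and $\hat H^0(W)=W/p$. If $r=n$, then $X=W$ and $\gamma_n$ is a unit, and the proposition follows from \eqref{eq:p} and \eqref{eq:sym}. Assume from now on that $r<n$.

We first analyze $Y=\Delta_r\otimes_{R_r}R_{r+1}$. Since
$$
y_{r+1}=\prod_{a\in\F_p}\bigl(y_r+_{F_r}[a]_{F_r}(s)\bigr),
$$
the ring $Y$ is free over the local ring $\Delta_{r+1}$, with basis $1,y_r,\ldots,y_r^{p-1}$. The element $s$ is a non-zero-divisor on $Y$, and $\sigma=1+s\delta$ for a unique $\Delta_{r+1}$-linear operator $\delta$. Modulo the maximal ideal of $\Delta_{r+1}$, the ring $Y$ becomes $k[y_r]/(y_r^p)$, and $\delta$ becomes a derivation with $\delta(y_r)\equiv1$ modulo $y_r$. Therefore
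$$
\delta(y_r),\ \delta(y_r^2),\ \ldots,\ \delta(y_r^{p-1}),\ y_r^{p-1}
$$
is another basis of $Y$ over $\Delta_{r+1}$. Consequently $\delta Y$ is a direct summand of the $\Delta_{r+1}$-module $Y$, with complement generated by $y_r^{p-1}$. The kernel of $\delta$ on $Y$ is $\Delta_{r+1}$, and its kernel on $Y/s$ is $\Delta_{r+1}/s$.

The element $\varepsilon_{r+1}$ is a unit multiple of $\varepsilon_rs^{p-1}$, so $s^{p-1}$ divides $p$ in $R_{r+1}$. Expanding the norm gives $N=s^{p-1}\nu$ on $Y$, where
$$
\nu=\delta^{p-1}+\frac{p}{s^{p-1}}\sum_{j=1}^{p-1}\frac1p\binom pj s^{j-1}\delta^{j-1}.
$$
The operator $\nu$ takes values in $\Delta_{r+1}$ and vanishes on $\delta Y$. Modulo the maximal ideal of $Y$ we have $\nu(y_r^{p-1})\equiv(p-1)!$, which is a unit. Thus $\nu$ induces an isomorphism $Y/\delta Y\cong\Delta_{r+1}$. We conclude that
$$
Y^\sigma=\Delta_{r+1},\qquad\hat H^0(Y)=\Delta_{r+1}/s^{p-1},\qquad\hat H^1(Y)=\delta Y/s\delta Y\subseteq Y/s.
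$$

The first sequence in \eqref{eq:two} now gives an exact sequence $0\to W\to X^\sigma\to\Delta_{r+1}\to0$, which proves (b). The second gives
$$
0\to\Delta_{r+1}/s^{p-1}\to\hat H^0(X)\to W/p\xrightarrow{\beta}\delta Y/s\delta Y\to\hat H^1(X)\to0.
$$
By the definition of the connecting homomorphism, $\beta$ is the projection
$$
W/p\to W/\gamma_r=X/(s,g)=Y/s
$$
followed by $\delta$. So $\beta$ is onto, which proves (a). There is also an exact sequence
$$
0\to\gamma_rW/pW\to\ker\beta\to\Delta_{r+1}/s\to0,
$$
and $\gamma_rW/pW\cong W/\varepsilon_r$ by \eqref{eq:p}.

Thus $\hat H^0(X)$ has a filtration with quotients $\Delta_{r+1}/s^{p-1}$, $(\Delta_r/\varepsilon_r)^{\oplus p^r}$ and $\Delta_{r+1}/s$. In $R_{r+1}$ the element $s$ is the product of the $p^r$ elements $x(v+\mathbf e_{r+1})$, $v\in\F_p^r$. The element $\varepsilon_r$ is a product of $p^r-1$ elements $x(v)$. Refining the filtration accordingly and applying \eqref{eq:sym} proves (c).
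\end{proof}

\subsection{Proof of Theorem \ref{ThmEven}}

(a) We use induction on $m$. For $m=0$ we have $E^0(BZ)=\Delta_0$. Let $m\geq1$, put $M=E^0(BP_m)$, and define $\lambda(a,b,c)=a_m$. The kernel of $\lambda$ is $P_{m-1}\times\Z/p$, where the second factor has coordinate $b_m$. A generator of the quotient acts on this kernel by $(a,b,c)\mapsto(a,b,c+b_m)$. By the K\"unneth isomorphism, $E^1(B\ker\lambda)=0$ and
$$
E^0(B\ker\lambda)=X(E^0(BP_{m-1}))\cong\bigoplus_rX(\Delta_r)^{\oplus I_{m-1}(r)},
$$
compatibly with $\sigma$ and $Q$. By Proposition \ref{PropTate}(a), Lemma \ref{LemGysin} applies. In particular $E^1(BP_m)=0$. Since $Z\subseteq\ker\lambda$, both restriction and multiplication by $z$ are maps of $Q$-modules.

As $zg_0(z)=[p](z)=0$, the ideal $zM$ is a $Q$-module over $R_1$, with $x_1$ acting as $z$. By Lemma \ref{LemGysin}(c) and Proposition \ref{PropTate}(c), its reduction modulo $x_1$ has a filtration with quotients $\Delta_r/x_1$, $1\leq r\leq n$. The multiplicity of $\Delta_r/x_1$ is
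$$
J(r)=p^rI_{m-1}(r-1)+p^r(p^r-1)I_{m-1}(r).
$$
These quotients are free over $R_1/x_1$, and $x_1$ is a non-zero-divisor on $zM$ by Lemma \ref{LemGysin}(b). So $zM$ is free over $R_1$. It satisfies hypothesis (a) of Theorem \ref{ThmRigid} for $\ell=1$ and $D=\bigoplus_r\Delta_r^{\oplus J(r)}$.

To check hypothesis (b) we use the character isomorphism (iv). A homomorphism $\alpha\colon\Z_p^n\to P_m/Z$ lifts to $P_m$ exactly when its image $U$ is isotropic. Its lifts then form a torsor under $\Omega$. Conjugation by an element with image $v\in P_m/Z$ translates each lift by $\omega(v,\alpha(-))\in\Omega$. So the conjugacy classes of lifts form the $\Omega$-set $\Omega/\alpha^*(U^*)$. Surjections $\Z_p^n\to U$ correspond to injections $U^*\to\Omega$, and \eqref{eq:gen} gives
\begin{equation}\label{eq:char}
M\otimes_RL\cong\bigoplus_U\Delta_{\dim U}\otimes_RL.
\end{equation}
The value of $z$ on a lift of $\alpha$ is the coordinate of the point $\lambda\alpha\in\Omega$. Thus $zM\otimes_{R_1}L$ consists of the functions on the classes with $\lambda\alpha=\mathbf e_1$. These come from the injections $U^*\to\Omega$ which send $\lambda|_U$ to $\mathbf e_1$. By \eqref{eq:gen} again,
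$$
zM\otimes_{R_1}L\cong\bigoplus_{\lambda|_U\neq0}\Delta_{\dim U}\otimes_{R_1}L.
$$

We count these subspaces. The hyperplane $\ker\lambda/Z$ is the sum of a symplectic space of dimension $2m-2$ and a one-dimensional radical. It has $I_{m-1}(r-1)$ isotropic $r$-dimensional subspaces which contain the radical, and $p^rI_{m-1}(r)$ which do not. The product formula for $I_m(r)$ gives
$$
I_m(r)=(1+p^r)I_{m-1}(r-1)+p^{2r}I_{m-1}(r),
$$
that is,
\begin{equation}\label{eq:count}
I_m(r)=J(r)+I_{m-1}(r-1)+p^rI_{m-1}(r).
\end{equation}
So exactly $J(r)$ isotropic $r$-dimensional subspaces have $\lambda|_U\neq0$. This verifies hypothesis (b), and Theorem \ref{ThmRigid} gives $zM\cong\bigoplus_r\Delta_r^{\oplus J(r)}$.

By Lemma \ref{LemGysin}(a) and Proposition \ref{PropTate}(b), $M/zM$ has a filtration by standard modules in which $\Delta_r$ occurs $I_{m-1}(r-1)+p^rI_{m-1}(r)$ times. By \eqref{eq:count}, $M$ has a filtration by standard modules in which $\Delta_r$ occurs $I_m(r)$ times. In particular $M$ is free over $R$. In view of \eqref{eq:char}, Theorem \ref{ThmRigid} with $\ell=0$ completes the proof of (a).

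\smallskip
(b) Let $A$ be a central subgroup of a finite $p$-group $G$, and let $A\subseteq A'$ with $A'$ a finite abelian $p$-group. Form the central product $G\circ_AA'=(G\times A')/A$. Characters of $A$ extend to $A'$, so $E^*(BA')\to E^*(BA)$ is onto. The Leray--Hirsch theorem for the fibration
$$
BA\to BG\times BA'\to B(G\circ_AA')
$$
shows that $E^*(BG)\otimes_{E^*}E^*(BA')$ is free over $E^*(B(G\circ_AA'))$ on $|A|^n$ generators of degree zero. By (i), $G$ is even if and only if $G\circ_AA'$ is even.

Now suppose that $[G,G]$ has order $p$, and let $A$ be the center of $G$. Commutators and $p$-th powers are central, so $G/A$ is a symplectic vector space over $\F_p$, of dimension $2m$ say. Choose $A'$ so that every element of $A$ is a $p$-th power in $A'$. Then a symplectic basis of $G/A$ lifts to elements of order $p$ in $G\circ_AA'$. These elements generate a copy of $P_m$, and $G\circ_AA'\cong P_m\circ_ZA'$. Since $P_m$ is even by (a), so is $G$. \qed

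\section{Classes which are not transferred Euler classes}

In this section $G$ is an extraspecial group of order $p^{1+2m}$, of either type, and $Z$ is its center.

\begin{Thm}\label{ThmBad}
Let $n\geq2$, and suppose that $p^{m-1}>m$, that is, $|G|\neq p^3,32$. Then $\T(G)\neq E^0(BG)$. Hence $G$ is not good at height $n$.
\end{Thm}

We compare the two sides by means of the homomorphism
$$
\overline{\Res}\colon E^0(BG)\to E^0(BZ)/p=R[[y]]/(p,[p](y)).
$$

\begin{Lem}\label{LemUpper}
$\overline{\Res}\,\T(G)$ is contained in the image of $R[[y^{p^m}]]$.
\end{Lem}

\begin{proof}
Since $Z$ is central, the double coset formula gives
$$
\Res^G_Z\Tr_H^G(f)=[G:HZ]\,\Tr_{H\cap Z}^Z\Res^H_{H\cap Z}(f).
$$
As $Z$ is the Frattini subgroup, $HZ\neq G$ whenever $H\neq G$. So $\overline{\Res}$ kills the transfers from proper subgroups.

It remains to consider products of Euler classes of irreducible representations of $G$. A linear character is trivial on $Z$, so its Euler class restricts to zero. Any other irreducible representation has dimension $p^m$, and its Euler class restricts to $[a](y)^{p^m}$ for some $a$. Modulo $p$ this is a series in $y^{p^m}$.
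\end{proof}

Write $G$ as a central product of $m$ groups of order $p^3$. Let $V_i$ be the $p$-dimensional irreducible representation of the $i$-th factor on which $Z$ acts by the inverse of the standard character. Then $G$ acts on $V_1\otimes\cdots\otimes V_m$, and it preserves the Segre variety
$$
\mathbf P=P(V_1)\times\cdots\times P(V_m)\subseteq P(V_1\otimes\cdots\otimes V_m).
$$
Let $\xi$ be the dual of the tautological line bundle on $\mathbf P$, and let
$$
\pi_!\colon E^0(EG\times_G\mathbf P)\to E^0(BG)
$$
be the Gysin homomorphism.

\begin{Lem}\label{LemLower}
For every $j\geq0$ there is a series $f\in R[[y]]$ such that
$$
\overline{\Res}\,\pi_!f(e(\xi))=u_1^{m-1}y^{pj}.
$$
\end{Lem}

\begin{proof}
Write $E^0(\mathbf CP^{p-1})=R[h]/(h^p)$, where $h$ is the Euler class of $\OO(1)$. Define an operator $\mathcal I$ on $R[[y]]$ by
$$
(\mathcal If)(y)=\int_{\mathbf CP^{p-1}}f(y+_Fh),\qquad \int_{\mathbf CP^{p-1}}h^i=[\mathbf CP^{p-1-i}].
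$$
The group $Z$ acts trivially on $\mathbf P$, and by the standard character on $\xi$. So over $BZ$ the class $e(\xi)$ becomes $y+_Fh_1+_F\cdots+_Fh_m$. Integrating over one factor at a time, we find that $\pi_!f(e(\xi))$ restricts to $\mathcal I^mf$.

The series $\mathcal If$ is obtained from a Gysin image in the universal projective bundle over $BU(p)$ by restriction to the scalar matrices. It is therefore a series in the Chern classes $\binom piy^i$, and modulo $p$ it is a series in $y^p$. Also $(y+_Fh)^p\equiv y^p$ modulo $(p,h^p)$. Hence modulo $p$ we have an $(R/p)[[y^p]]$-linear map
$$
\mathcal I\colon (R/p)[[y]]\to(R/p)[[y^p]].
$$
It is onto, because $\mathcal I(y^{p-1})$ has constant term $1$. Finally $\mathcal I(1)=[\mathbf CP^{p-1}]\equiv u_1$ modulo $p$. By linearity $\mathcal I^mf\equiv u_1^{m-1}\mathcal If$, and it suffices to choose $f$ with $\mathcal If\equiv y^{pj}$.
\end{proof}

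\begin{proof}[Proof of Theorem \ref{ThmBad}]
We show that not all of the classes $\pi_!f(e(\xi))$ lie in $\T(G)$. Suppose that they do. Put
$$
w=y^p,\qquad q=p^{m-1},\qquad d=p^{n-1}-1,\qquad j=(q-m)d.
$$
The hypotheses give $d\geq1$ and $j\geq1$. By Lemmas \ref{LemUpper} and \ref{LemLower} there is a power series $\psi$ over $R$ with
\begin{equation}\label{eq:cong}
u_1^{m-1}w^j\equiv\psi(w^q)\pmod{p,\,[p](y)}.
\end{equation}
Setting $y=0$ shows that $\psi(0)\in pR$.

Reduce further modulo $u_2,\ldots,u_{n-1}$. Then $[p](y)$ becomes
$$
u_1w+_Fw^{d+1}=w\,(u_1\cdot\text{unit}+w^d)
$$
in $k[[u_1,w]]$. The vanishing of the second factor expresses $u_1$ as a series $u\in k[[w]]$ of order exactly $d$. Substituting $u_1=u$ in \eqref{eq:cong}, we obtain
$$
u^{m-1}w^j\in w^q\,k[[u,w^q]]\subseteq k[[w]].
$$

The ring $k[[w]]$ is free of rank $d$ over $k[[u]]$. By the Cayley--Hamilton theorem, $w^qk[[u,w^q]]$ is spanned over $k[[u]]$ by the elements $w^{qa}$ with $1\leq a\leq d$. Their orders are distinct modulo $d$, because $q$ is prime to $d$. So every nonzero element of this module has order $qa+db$ with $1\leq a\leq d$ and $b\geq0$.

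But $u^{m-1}w^j$ has order $(q-1)d$. The equation $qa+db=(q-1)d$ forces $a=d$, and then $b=-1$. This contradiction proves that $\T(G)\neq E^0(BG)$. The last assertion follows from (ii).
\end{proof}

\section{Transfer and the ring $E^0(BG)$}

In this section we show that the failure found in Theorem \ref{ThmBad} is confined to codimension at least two in $\Spec R$.

\begin{Thm}\label{ThmSat}
Let $G$ be any finite group and let $n\geq2$.

{\rm(a)} $E^0(BG)/\T(G)$ is annihilated by a power of the ideal $(p,u_1)$.

{\rm(b)} If $G$ is even at height $n$, then as a ring
$$
E^0(BG)=\{\,f\in\T(G)[1/p]\ :\ u_1^af\in\T(G)\text{ for some }a\geq0\,\}.
$$
\end{Thm}

For an even group, (iv) embeds $\T(G)$ in the ring of class functions. There it is given explicitly by the formal group law and the induction formula \cite[Theorem D]{HKR}. So part (b) is a purely algebraic description of $E^0(BG)$. By Theorem \ref{ThmEven} it applies to all extraspecial groups.

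We follow the method of Schlank and Stapleton \cite{SS} and reduce to height one. Let $E'=L_{K(1)}E$ and $R'=E'^{\,0}=R[1/u_1]^\wedge_p$. We recall Stapleton's character theorem \cite{S1}; see also \cite[Section 2]{SS}. There is a faithfully flat $R'$-algebra $C$ and a natural ring isomorphism
\begin{equation}\label{eq:trans}
(\Phi_\alpha)\colon C\otimes_RE^0(BG)\cong\prod_{\alpha\in\Hom(\Z_p^{n-1},G)/G}C\otimes_{R'}E'^{\,0}(BC_G(\alpha)).
\end{equation}
Here $C_G(\alpha)$ is the centralizer of the image of $\alpha$. Let $\Lambda=(\Z/p^a)^{n-1}$ with $a$ large. The map $\Phi_\alpha$ is induced by the homomorphism $\Lambda\times C_G(\alpha)\to G$, together with a ring homomorphism $E^0(B\Lambda)\to C$ which sends the Euler classes of nontrivial characters to units. By \cite[Theorem 2.18]{S2},
\begin{equation}\label{eq:tr}
\Phi_\alpha(\Tr_H^Gf)=\sum_\beta\Tr_{C_H(\beta)}^{C_G(\alpha)}\Phi_\beta(f).
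\end{equation}
The sum is over the $H$-conjugacy classes of homomorphisms $\beta\colon\Z_p^{n-1}\to H$ which are conjugate to $\alpha$ in $G$, and $C_H(\beta)$ is embedded in $C_G(\alpha)$ by such a conjugation.

We write $\Rep(\Gamma)$ for the complex representation ring of $\Gamma$. The following comparison is made in \cite{SS} and \cite{BS1} under a projectivity hypothesis. We include the proof to show that the hypothesis always holds.

\begin{Lem}\label{LemK}
Let $\kappa$ be an algebraically closed field over $R'/p$. For finite $p$-groups $\Gamma$ there is a natural ring isomorphism
$$
\kappa\otimes_{R'}E'^{\,0}(B\Gamma)\cong\kappa\otimes\Rep(\Gamma),
$$
under which transfer corresponds to induction.
\end{Lem}

\begin{proof}
Let $K_p$ be $p$-adic $K$-theory, and put $E''=L_{K(1)}(E'\wedge K_p)$. By Landweber exactness its coefficients are even and $p$-torsion free, and $E''^{\,0}/p$ classifies isomorphisms between the height one formal group over $R'/p$ and the multiplicative group. So $E''^{\,0}/p$ is faithfully flat over $R'/p$, and the map $R'\to\kappa$ extends to $E''^{\,0}$.

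By Atiyah's completion theorem $K_p^0(B\Gamma)=\Z_p\otimes\Rep(\Gamma)$, and $L_{K(1)}(K_p\wedge B\Gamma_+)$ is an even free $K_p$-module of finite rank. Hence $L_{K(1)}(E''\wedge B\Gamma_+)$ is an even free $E''$-module of finite rank. By faithfully flat descent, $(E'/p)_*(B\Gamma)$ is even, finitely generated and projective. By $p$-completeness the same holds for the $E'$-module $L_{K(1)}(E'\wedge B\Gamma_+)$. Taking duals gives
$$
E''^{\,0}\otimes_{R'}E'^{\,0}(B\Gamma)\cong E''^{\,0}(B\Gamma)\cong E''^{\,0}\otimes\Rep(\Gamma).
$$
These isomorphisms are induced by maps of ring spectra, so they respect products, pullbacks and transfers. Now extend scalars to $\kappa$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmSat}]
(a) The transfer from a Sylow $p$-subgroup is onto, so we may assume that $G$ is a $p$-group. The module $E^0(BG)/\T(G)$ is finitely generated. By (iii) and (iv) it is annihilated by a power of $p$. It remains to show that its support contains no prime $\mathfrak p$ with $p\in\mathfrak p$ and $u_1\notin\mathfrak p$.

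By faithful flatness there is a homomorphism from $C$ to an algebraically closed field $\kappa$ whose kernel meets $R$ in $\mathfrak p$. From \eqref{eq:trans} and Lemma \ref{LemK} we get
$$
\kappa\otimes_RE^0(BG)\cong\prod_\alpha\kappa\otimes\Rep(C_G(\alpha)).
$$
Each factor is a local Artinian ring with residue field $\kappa$. Let $\T_\kappa(G)$ be the image of $\kappa\otimes_R\T(G)$. We must show that it is the whole product.

Fix $\alpha$ and put $\Gamma=C_G(\alpha)$. Every irreducible character of $\Gamma$ has the form $\Ind_H^\Gamma\chi$, where $\chi$ is linear and $H$ contains the center of $\Gamma$. In particular the image of $\alpha$ is a central subgroup of $H$. By \eqref{eq:tr} it suffices to find an element of $\T_\kappa(H)$ whose component at $\alpha$ is $\chi$ and whose other components vanish.

The character $\chi$ is pulled back from a cyclic group, which is good. By naturality $\T_\kappa(H)$ contains an element whose component at $\alpha$ is $\chi$. So it suffices to show that $\T_\kappa(H)$ contains the idempotent of the factor $\alpha$. Since $\T_\kappa(H)$ is a subalgebra, this holds provided that for each $\beta\neq\alpha$ some element of $\T_\kappa(H)$ has different residues at $\alpha$ and $\beta$.

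The residue at $\beta$ is given by the composite
$$
E^0(BH)\xrightarrow{\beta^*}E^0(B\Lambda)\to C\to\kappa.
$$
For characters $\theta\neq\theta'$ of $\Lambda$, the difference $e(\theta)-e(\theta')$ is a unit multiple of $e(\theta/\theta')$. So $e(\theta)$ and $e(\theta')$ have distinct images in $\kappa$. It follows that the residues at $\beta$ of the Chern classes of a representation $W$ of $H$ determine the representation $\beta^*W$.

Choose $v$ with $\alpha(v)\neq\beta(v)$, and an irreducible representation $W$ on which these two elements act differently. As $\alpha(v)$ acts by a scalar, $\alpha^*W$ and $\beta^*W$ are not isomorphic. Hence some Chern class of $W$ has different residues at $\alpha$ and $\beta$. It lies in $\T(H)$ by (iii), and (a) is proved.

(b) Now $E^0(BG)$ is free over $R$, and $\T(G)[1/p]=E^0(BG)[1/p]$. By (a), $E^0(BG)$ is contained in the right side. Conversely, let $f\in E^0(BG)[1/p]$ satisfy $u_1^af\in E^0(BG)$. Since $p,u_1$ is a regular sequence on $E^0(BG)$, we have $f\in E^0(BG)$.
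\end{proof}

\section{Applications}

\subsection{Even groups which are not good}

Theorems \ref{ThmEven} and \ref{ThmBad} together disprove the conjecture stated in the introduction.

\begin{Cor}
Let $G$ be extraspecial of order $p^{1+2m}$. For every $n\geq1$ the ring $K(n)^*(BG)$ is concentrated in even degrees, and its dimension over $K(n)^*$ is
$$
\sum_{r=0}^{\min(m,n)}I_m(r)\,p^{n-r}\prod_{i=0}^{r-1}(p^n-p^i).
$$
If $|G|\neq p^3,32$ and $n\geq2$, it is not spanned by transferred Euler classes.
\end{Cor}

\begin{proof}
Only the dimension remains to be checked. It is the rank of $E^0(BG)$. The count leading to \eqref{eq:char} uses only the commutator form, so it applies to $G$.
\end{proof}

\subsection{Brown--Peterson cohomology}

\begin{Cor}
Let $G$ be a finite group whose Sylow $p$-subgroup has commutator subgroup of order at most $p$. Then $BP^*(BG)$ is concentrated in even degrees and has no $p$-torsion. At every height $E^0(BG)$ is free and is detected on abelian subgroups.
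\end{Cor}

\begin{proof}
By the transfer and Theorem \ref{ThmEven}(b), $G$ is even at all heights. By a theorem of Ravenel, Wilson and Yagita \cite{RWY}, this implies that $BP^*(BG)$ is even and Landweber flat; see also \cite[Proposition 3.22]{BS2}. The last assertion follows from (i) and (iv).
\end{proof}

\subsection{Chow rings}

Totaro \cite[Section 4]{T} considered the conjecture that the Chow ring of $BG$ over $\mathbf C$ is generated by transferred Euler classes for every finite group $G$. Guillot \cite{Gu} deduced a counterexample at $p=2$ from \cite{SY1}. According to the introduction of \cite{Ch}, only one such group has been known. We obtain infinitely many at each prime.

\begin{Cor}
Let $G$ be an extraspecial $p$-group of order other than $p^3$ and $32$. Then the ring $CH^*(BG)$ is not generated by transfers of products of Chern classes of representations of subgroups.
\end{Cor}

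\begin{proof}
Suppose that it is. Choose an increasing sequence of smooth varieties $X_i=U_i/G$, where $U_i$ is an open subset of a representation, $G$ acts freely on $U_i$, and the codimension of the complement tends to infinity. By the localization sequence, $CH^*(BG)\to CH^*(X_i)$ is onto.

The algebraic cobordism of $X_i$ vanishes in degrees above $\dim X_i$, and its quotient by the augmentation ideal of the Lazard ring is $CH^*(X_i)$ \cite[Theorem 1.2.19]{LM}. By descending induction on the degree, it is generated as an algebra over the Lazard ring by transfers of products of Chern classes.

Take $n=2$. The realization map from algebraic cobordism to $E^0(X_i)$ respects Chern classes and projective pushforwards. The classes $\pi_!(e(\xi)^j)$ of Section 5 are algebraic. By (ii) and (iii), their restrictions to $X_i$ therefore lie in the image of $\T(G)$.

All the $R$-modules involved are finitely generated, hence compact. So $E^0(BG)=\lim_iE^0(X_i)$, and an element whose restrictions all lie in the image of $\T(G)$ belongs to $\T(G)$. Thus $\pi_!(e(\xi)^j)\in\T(G)$ for all $j$. As $\T(G)$ is closed, it contains $\pi_!f(e(\xi))$ for every power series $f$. This contradicts the proof of Theorem \ref{ThmBad}.
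\end{proof}

\end{document}
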